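\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\V}{\mathbb V}
\newcommand{\HH}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\sK}{\mathsf K}
\newcommand{\fu}{\mathfrak u}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\GL}{\operatorname{GL}}
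\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dR}{\operatorname{dR}}
\newcommand{\cyc}{\operatorname{cyc}}

\numberwithin{equation}{subsection}

\begin{document}

\title[Critical values for weakly regular motives]{On critical values of $L$-functions of weakly regular potentially automorphic motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study potentially automorphic motives in which each Hodge number may occur twice, twisted by conjugate self-dual Hecke characters of large infinity type. We prove Deligne's conjecture, over the field of coefficients, at every critical integer to the right of the centre, provided that the determinant has the expected period. This condition is necessary, and it is automatic for symplectic motives such as abelian surfaces. The main tool is a reciprocity law for theta kernels in the higher coherent cohomology of unitary Shimura varieties.
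\end{abstract}

\maketitle

\section{Introduction}

This paper proves cases of Deligne's conjecture for twists of potentially automorphic motives which need not be regular. Let $K$ be a totally real field, and let $L/K$ be a CM extension with non-trivial automorphism $\iota$. Let $M$ be a pure realization over $K$ with coefficients in $E\subset\C$, and with Hodge numbers $p_1(\tau)\geq\dots\geq p_n(\tau)$ at the embedding $\tau$. We call $M$ \emph{weakly regular} if no value is taken more than twice. Such an $M$ is potentially automorphic over $L$ if, after a totally real Galois extension of $K$, the realization $M_L$ looks like the motive of a cuspidal representation of $\GL_n$ coming from a unitary group; see Definition \ref{dfn:aut}. For an algebraic Hecke character $\chi$ of $L$ with values in $E$, we put $M(\chi)=M\otimes_E\Res_{L/K}[\chi]$. Our main result (Theorem \ref{thm:pot} and Corollary \ref{coro:K}) reads as follows.

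\begin{thm*}
Let $M$ be a weakly regular realization over $K$ which is potentially automorphic over $L$. Let $\chi$ have infinity type $(n_\tau)_{\tau\in\Hom(L,\C)}$. Assume that:
\begin{itemize}
\item[(1)] $\chi\chi^{\iota}$ is a power of the norm, and
\item[(2)] $|n_\tau-n_{\bar\tau}|>p_1(\tau)-p_n(\tau)$ for every $\tau$.
\end{itemize}
Then, for every critical integer $k$ of $M(\chi)$ to the right of the centre and every large finite set of places $S$,
\[ \Delta(M)\,\frac{L^{S}(M(\chi),k)}{c^{+}(M(\chi)(k))}\in E^{\times}\subset(E\otimes\C)^{\times}. \]
\end{thm*}

Here $\Delta(M)$ is the period of $\det M\otimes[\omega]^{-1}$, where $\omega$ is the Hecke character giving the Galois action on $\det M$. It is $1$ if $M$ has an alternating polarization, and the theorem is then exactly Deligne's conjecture. Its square is in $E^\times$ if $M$ has a symmetric polarization. The theorem applies to every abelian surface over $K$ with geometric endomorphism ring $\Z$ (Corollary \ref{coro:surfaces}).

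The starting point is the theorem of Barrera Salazar and Guerberoff \cite[Theorem 4.4.1]{BG}. It concerns regular $M$ and characters satisfying (1) and a stronger form of (2). It treats the integers $k$ at distance more than $n/2$ from the centre, at one embedding of $E$, up to an auxiliary number field $\tilde L$. It also assumes a good descent to a definite unitary group and, for odd $n$, a hypothesis on the period $\delta(M)$. Besides allowing repeated Hodge numbers, we reach all critical integers to the right of the centre, treat all embeddings together, and remove $\tilde L$ and the descent hypothesis. The hypothesis on $\delta(M)$ becomes the explicit factor $\Delta(M)$.

We now describe the proof. An irregular representation does not descend to a definite unitary group and does not occur in Betti cohomology. It does occur in the higher coherent cohomology of the Shimura variety $X_V$ of a quasi-split unitary group. We lift a class and a Serre dual class to a larger Shimura variety $X_W$ by the theta correspondence. By the Rallis inner product formula, the cup product of the two lifts is the critical value. Everything then depends on the rationality of the theta kernel as a coherent cohomology class on $X_V\times X_W$, which is Theorem \ref{thm:kernel}. When $V$ is very large, a vanishing theorem forces the kernel to have degree zero along $X_W$, so it can be tested at CM points. Restricting from a large space back to $V$ multiplies the kernel by a holomorphic theta function, and this may kill the class. We therefore enlarge the spaces in many ways at once, so that these theta functions have no common zero, and recover the class from a Koszul complex. No non-vanishing of central $L$-values is needed. The unknown constants are removed by comparison with a sum of Hecke characters, for which Deligne's conjecture is Blasius's theorem \cite{Bl}. Brauer induction, used as in \cite{BG}, finishes the proof.

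A few comments on the hypotheses are in order. Hypothesis (2) says that $\chi$ lies in the outermost critical interval, where the Deligne period depends on $M$ only through $\det M$. Hypothesis (1) is imposed by the theta correspondence, and weak regularity by coherent cohomology. We do not treat the central value; see Subsection \ref{ssec:left}. We use Mok's classification for quasi-split unitary groups \cite{Mok}, completed in \cite{AGIKMS}, and so we inherit its dependence on the stabilization of the twisted trace formula.

We end with the background. For regular motives, critical values were related to periods on unitary groups by Harris \cite{H97}, Guerberoff \cite{Gu}, and Guerberoff and Lin \cite{GL}. More recent work of Grobner, Harris and Lin \cite{GHL}, of Januszewski \cite{Ja} and of Chen \cite{Ch} treats Rankin--Selberg products, again of regular representations. The device of comparing two representations with the same archimedean component is used systematically in \cite{Ch}. For modular forms of weight one, results of our kind go back to Shimura \cite{Sh}. We know of no earlier result for weakly regular motives of arbitrary rank. The idea of proving that the theta correspondence is rational, and applying this to $L$-values, is due to Harris \cite{H99}, who treated lifts of holomorphic forms. Our cocycle is a coherent analogue of those of Kudla and Millson \cite{KM} and of Bergeron, Millson and Moeglin \cite{BMM}. The vanishing theorem is modelled on Borel's stability argument \cite{Bo}, and the archimedean non-vanishing on Li's positivity argument \cite{Li90}.

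\subsection{Organization of the paper}
Section \ref{sec:motives} contains the period computation. Section \ref{sec:kernel} constructs the theta kernels and proves their reciprocity law. In Section \ref{sec:values} we deduce the Galois equivariance of a quotient of automorphic $L$-values (Proposition \ref{prop:ratio}). Section \ref{sec:main} proves the main theorems, first for automorphic and then for potentially automorphic realizations. Section \ref{sec:remarks} treats abelian surfaces and lists what is not proved.

\subsection*{Notation and conventions}
We put $g=[K:\Q]$ and $J_F=\Hom(F,\C)$ for a number field $F$. We let $\varepsilon$ be the quadratic character of $L/K$, and $T=U(1)$ the norm one torus. For $x,y\in(E\otimes\C)^\times$, we write $x\sim_E y$ if $x/y\in E^\times$. Such a relation may be checked after enlarging $E$. The components of $x$ are $x_\phi$, for $\phi\in J_E$, and $1\in J_E$ is the given embedding. The Schur functor of a partition $\lambda$ is $S_\lambda$. For a highest weight $\lambda$ of $\GL_b$, we write $\lambda+j$ for its twist by $\det^j$. The \emph{sign} of a conjugate self-dual cuspidal representation $\Sigma$ of $\GL_n(\A_L)$ is the sign $\pm$ for which $L(s,\Sigma,\mathrm{As}^{\pm})$ has a pole at $s=1$.

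\section{Motives and periods}\label{sec:motives}

\subsection{Extremal realizations}
Our conventions on realizations and Hecke characters are those of \cite[Section 2]{BG}. In particular, the $\lambda$-adic realizations are strictly compatible. Let $N$ be a realization over $L$ with coefficients in $E$, of rank $n$ and pure of weight $w$. Let $p_1(\tau)\geq\dots\geq p_n(\tau)$ be its Hodge numbers at $\tau\in J_L$ and $1\in J_E$.

We call $N$ \emph{extremal} of type $\Phi$ if $\Phi$ is a CM type and $p_1(\tau)<w/2$ for all $\tau\in\Phi$. The critical integers are then those with
\begin{equation}\label{eqn:crit}
p_1(\tau)<k\leq w-p_1(\tau)\qquad(\tau\in\Phi),
\end{equation}
and the centre is $(w+1)/2$. Every factor of $E\otimes L$ has an embedding of the form $1\otimes\tau$. Hence, for critical $k$, we have $F^kN_{\dR}=(1-e)N_{\dR}$ for an idempotent $e\in E\otimes L$ which depends only on $\Phi$. For $\phi\in J_E$, let $\Phi_\phi$ be the CM type of those $\tau$ with $(\phi\otimes\tau)(e)=1$.

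\subsection{Deligne periods}
Let $R$ be any realization over $L$. Choose an $E\otimes L$-basis of $R_{\dR}$, and $E$-bases of the Betti realizations $R_\tau$ which correspond under $F_\infty:R_\tau\to R_{\bar\tau}$. Let $\delta_\tau(R)\in(E\otimes\C)^\times$ be the determinant of the comparison isomorphism at $\tau$, and put
\[ \delta_\Phi(R)=\Big(\prod_{\tau\in\Phi_\phi}\delta_\tau(R)_\phi\Big)_{\phi\in J_E}. \]
This is well defined modulo $E^\times$. It depends only on $\det R$, and it is multiplicative on realizations of rank one.

\begin{lemma}\label{lemma:period}
Let $N$ and $N_0$ be extremal of type $\Phi$ and rank $n$, and let $k$ be critical for both. Then
\[ c^+(N(k))/c^+(N_0(k))\sim_E\delta_\Phi\big(\det N\otimes(\det N_0)^{-1}\big). \]
\end{lemma}

\begin{proof}
We may assume that $k=0$. Then $c^+(N)$ is the determinant of the map $(\bigoplus_\tau N_\tau)^+\otimes\C\to eN_{\dR}\otimes\C$. On the source we use the basis of vectors $x+F_\infty x$. On the target we use the product of the de Rham basis with an $E$-basis of $e(E\otimes L)$. The $\phi$-component of the target is $\bigoplus_{\tau\in\Phi_\phi}N_{\dR}\otimes_{\phi\otimes\tau}\C$, with one summand for each real place of $K$. In these coordinates the map is block diagonal, and the blocks have determinants $\delta_\tau(N)_\phi$. The change of coordinates on the target is the same for $N$ and $N_0$.
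\end{proof}

\section{Theta kernels in coherent cohomology}\label{sec:kernel}

\subsection{Unitary Shimura varieties}\label{ssec:shimura}
A \emph{graded space} is a hermitian space $\V$ over $L$ with an orthogonal basis whose vectors are given degrees in $\{1,0,-1\}$. We require the norm of a basis vector to be totally positive in degree $0$ and totally negative otherwise. Let $\V^j$ be the part of degree $j$, and let $\gamma:T\to U(\V)$ act on $\V^j$ by $u^j$. We call $\V$ \emph{two-step} if $\V^1=0$ or $\V^{-1}=0$. In that case, let $G_\V$ be $U(\V)$ if $\V$ is indefinite, and the diagonal torus of $U(\V)$ otherwise.

Fix a CM type $\Phi$, and define $h_\Phi:\C^\times\to T(K\otimes\R)$ by $h_\Phi(z)=(\bar z/z)_{\tau\in\Phi}$. If $G$ is a product of groups $G_\V$, then $\gamma\circ h_\Phi$ defines a tower $X$ of complex Shimura varieties, with base point $[\gamma\circ h_\Phi,1]$. We write $X_\V$ when $G=G_\V$. Let $\sK$ be the corresponding maximal compact subgroup. The antiholomorphic tangent space is $\fu=\bigoplus_{\tau\in\Phi}\fu_\tau$, where $\fu_\tau$ is the part of degree $1$ of the Lie algebra at $\tau$.

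A representation $\cE$ of $\sK$ defines an automorphic vector bundle. We write $H^\bullet(X,\cE)$ for the cohomology of its \emph{canonical extension} to smooth toroidal compactifications, in the limit over the levels. In any finite diagram of such varieties, levels and cone decompositions are chosen compatibly. We use three facts.

\begin{enumerate}[(C1)]
\item The groups $H^\bullet(X,\cE)$ are computed by the Dolbeault complex
\[ \Hom_\sK(\textstyle\bigwedge^\bullet\fu\otimes\cE^\vee,\mathcal C), \]
where $\mathcal C$ consists of the smooth functions on $G(K)\backslash G(\A_K)$ all of whose derivatives have moderate growth. This complex comes from a fine resolution, so the description is compatible with pull-backs and products. One may replace $\mathcal C$ by the space of automorphic forms \cite{Su}. Cuspidal harmonic forms inject into the interior cohomology, every interior class is represented by a square integrable harmonic form, and Serre duality against cusp forms is given by integration \cite{H90}.

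\item If $\V$ is indefinite, the boundary of the minimal compactification of $X_\V$ has codimension $c=g(\dim\V-1)$. In degrees less than $c-1$, the groups $H^\bullet(X_\V,\cE)$ equal the cohomology of the open variety \cite{Lan}.

\item Let $\sigma\in\Aut(\C)$, and let a prime denote objects formed with the CM type $\sigma\Phi$. There are Hecke equivariant isomorphisms $\sigma X\cong X'$, taking the bundle $\V^j_\tau$ to $\V^j_{\sigma\tau}$. They are compatible with tensor operations, with canonical extensions, and with homomorphisms of groups which respect $\gamma$.
\end{enumerate}

Fact (C3) is the conjugation theorem for Shimura varieties and automorphic vector bundles (\cite[II.4, III.5, V]{Mi}, \cite[\S1]{BHR}), applied at the special point $\gamma\circ h_\Phi$. In that theorem $G$ is twisted through $\gamma$ by a $T$-torsor which is independent of $G$ and trivial at the finite places. The torsor is trivial at the real places too, since twisting $U(1,1)$ must preserve the dimension of its Shimura variety. So it is trivial, by the Hasse norm theorem. The resulting automorphism of the finite adelic group is conjugation by an element of $\gamma(T(\A_{K,f}))$, and we remove it by a right translation.

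\subsection{The Weil representation}\label{ssec:weil}
Let $\psi$ be the standard additive character of $\A_K/K$. Choose a Hecke character $\mu$ of $L$ which extends $\varepsilon$ and satisfies $\mu_\tau(z)=(z/\bar z)^{-1/2}$ for $\tau\in\Phi$. Choose $\delta\in L^\times$ with $\delta^\iota=-\delta$. The symplectic form $\Tr_{L/K}\delta(\cdot,\cdot)$ and Kudla's splitting \cite{K94} attached to $\mu$ give a Weil representation $\omega=\omega_\infty\otimes\omega_f$ of $U(\V)(\A_K)$, with theta functions $\theta$. We regard its space as the tensor product of the spaces attached to the basis lines.

We fix the common sign of the numbers $\tau(\delta)/i$, for $\tau\in\Phi$, so that the Fock model at $\tau$ has the following form. It is the polynomial ring in variables $y_l$, $z_l$, $x_l$ attached to the normalized basis vectors of degrees $1$, $0$, $-1$. The matrix unit $E_{AB}$ acts by $\mathsf a_A\mathsf b_B$, where $(\mathsf a,\mathsf b)$ is $(-\partial_y,y)$, $(z,\partial_z)$ or $(-\partial_x,x)$ respectively. We say that $(\mu,\delta)$ is \emph{adapted} to $\Phi$. As a representation of $\prod_jU(\V_\tau^j)$,
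\[ \C[z]=\Sym(\V^0_\tau)\otimes(\det\V^1_\tau\otimes\det\V^{-1}_\tau)^{-1}. \]

Now fix $\sigma\in\Aut(\C)$. Define $\mu'$ by $\mu'\|\cdot\|^{1/2}=\sigma\circ(\mu\|\cdot\|^{1/2})$ on the finite id\`eles, and $\cyc(\sigma)\in\hat\Z^\times$ by $\sigma\psi_f(x)=\psi_f(\cyc(\sigma)x)$. By the transfer in class field theory, $\varepsilon(\cyc(\sigma))=(-1)^{|\sigma\Phi\setminus\Phi|}$. Consider the id\`ele with finite part $\cyc(\sigma)$ which is $-1$ at the real places where $\Phi$ and $\sigma\Phi$ differ, and $1$ at the others. It lies in $\ker\varepsilon=K^\times N_{L/K}\A_L^\times$. Hence we can choose $\delta'$, with $(\mu',\delta')$ adapted to $\sigma\Phi$, such that
\begin{equation}\label{eqn:s}
\cyc(\sigma)\,\delta=ss^\iota\,\delta'\quad\text{for some }s\in\A_{L,f}^\times.
\end{equation}
The element $s$ is unique up to $T(\A_{K,f})$.

A \emph{map of type $s$} is a $\sigma$-linear bijection $t:\omega_f\to\omega'_f$ which takes the Heisenberg operator of each vector $v$ to that of $sv$. By the Stone--von Neumann theorem it exists, is unique up to a scalar, and is a restricted tensor product of local maps. The notion is compatible with orthogonal sums. Moreover, $t$ commutes with $U(\V)(\A_{K,f})$. Indeed, it does so up to a character, and we may replace $\V$ by the split space $\V\oplus-\V$. There the Siegel Levi subgroup acts in the Schr\"odinger model by translations times $(\mu\|\cdot\|^{1/2})\circ\det$, so the character is trivial by the definition of $\mu'$.

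\subsection{The kernel}
Let $G$ be as in Subsection \ref{ssec:shimura}, and let $G\to U(\V)$ be a homomorphism respecting $\gamma$, where $\V$ is any graded space. For a normalized basis vector $v_l$ of $\V^{-1}_\tau$ and $Z\in\fu_\tau$, regard $\zeta_l(Z)=Zv_l\in\V^0_\tau$ as a linear polynomial in $z$. Then $Z$ acts on $\C[z]$ as multiplication by $\sum_lx_l\zeta_l(Z)$. Let
\[ \alpha=\bigwedge_{l}\bigwedge_{\tau\in\Phi}\zeta_l,\qquad d=g\dim\V^{-1}. \]
For $P$ a polynomial in the variables $z$, the $d$-cochain $P\alpha$ on the abelian Lie algebra $\fu$ is closed, because $\zeta_l\wedge\alpha=0$. For $k\in\Z_{\geq0}^\Phi$, put
\[ \cE_k=\bigotimes_{\tau\in\Phi}\Sym^{k_\tau}(\V_\tau^0)^\vee\otimes\det\V^1_\tau. \]
For $\varphi\in\omega_f$, the rule $Z\otimes P\mapsto\theta(P\alpha(Z)\otimes\varphi)$, with $Z\in\bigwedge^d\fu$, is a $\sK$-equivariant cocycle. By (C1) it gives a class
\[ \Theta_k(\varphi)=\Theta^\V_k(\varphi)\in H^d(X,\cE_k), \]
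which depends equivariantly on $\varphi$ and is compatible with pull-back. If $G$ preserves a decomposition $\V=\V_1\oplus\V_2$, then on the level of cocycles
\begin{equation}\label{eqn:product}
\Theta^\V(\varphi_1\otimes\varphi_2)(P_1P_2)=\pm\,\Theta^{\V_1}(\varphi_1)(P_1)\wedge\Theta^{\V_2}(\varphi_2)(P_2).
\end{equation}
The sign comes from reordering the basis, and does not depend on $\Phi$.

The case of interest is $\V=V\otimes W$ and $G=U(V)\times U(W)$, where $V$ has degrees $0,1$ and $W$ has degrees $0,-1$. We write
\[ p=\dim V^0,\quad q=\dim V^1,\quad a=\dim W^0,\quad b=\dim W^{-1}, \]
and assume that these are positive. Then $d=gpb$. By Cauchy's formula, the polynomials in $z$ are the direct sum of the spaces
\[ R_{\lambda,\nu}(V,W)=\bigotimes_{\tau\in\Phi}S_{\lambda_\tau}(V^0_\tau)\otimes S_{\lambda_\tau}(W^0_\tau)\otimes S_{\nu_\tau}(V^1_\tau)\otimes S_{\nu_\tau}(W^{-1}_\tau). \]
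We write $\Theta_{\lambda,\nu}$ for the corresponding component of the kernel. From now on we often omit $\tau$ and the tensor product over $\Phi$.

\begin{thm}\label{thm:kernel}
Let $\sigma\in\Aut(\C)$. There exist $s$ as in (\ref{eqn:s}), $\beta\in(\C^\times)^\Phi$, and a map of type $s$ for each graded line, with the following property. If $t$ is the tensor product of these maps over the basis of $\V$, then
\begin{equation}\label{eqn:law}
\sigma\,\Theta_k(\varphi)=\beta^k\,\Theta'_k(t\varphi)
\end{equation}
in cohomology, for all $k$ and $\varphi$, in each of these cases:
\begin{enumerate}[(a)]
\item $\V$ is two-step and $X=X_\V$;
\item $\V=V\otimes W$ and $X=X_V\times X_W$.
\end{enumerate}
\end{thm}

Here $k$ is transported from $\Phi$ to $\sigma\Phi$ by $\sigma$. The proof takes up the rest of this section.

\subsection{Cohomology in low degrees}

\begin{lemma}\label{lemma:low}
Fix $p\geq1$, $a,b\geq0$, partitions $\lambda_\tau$ with at most $p$ parts, and partitions $\nu_\tau$ with exactly $b$ non-zero parts. Let $V=V^0\oplus V^1$ with $\dim V^0=p$ and $\dim V^1=N$, and let
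\[ \cE^\vee=S_\lambda(V^0)\otimes S_\nu(V^1)\otimes(\det V^1)^{-a}. \]
If $N$ is large in terms of the fixed data, then:
\begin{enumerate}[(i)]
\item $H^j(X_V,\cE)=0$ for $j<gpb$;
\item every class of degree $gpb$ is represented by a square integrable harmonic form. Such a form has degree $pb$ at each $\tau$, and its values have $U(V^1_\tau)$-type $S_{\nu_\tau+(p^b)}\otimes\det^{-a}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A spectral gap.} We work at one place, in degree $j\leq pb$, with any unitary representation of $U(p,N)$. After twisting by $\det^a$, we have $\cE^\vee=S_\nu(V^1)\otimes S_{\lambda+a}(V^0)$. For an irreducible representation $F$ of $\sK$, put $c(F)=\|F+\rho\|^2-\|\rho\|^2$, where $\rho$ belongs to the positive system containing the roots of $\fu$. By the Okamoto--Ozeki formula, the suitably normalized Laplacian on $\Hom_\sK(\bigwedge\fu\otimes F,\cdot)$ is $c(F)$ minus the Casimir operator. It is non-negative. So on cochains for $\cE$ with values in a $\sK$-type $F_1$, the Laplacian is at least $c(\cE^\vee)-c(F)$, for any $F$ with $F_1\subset\bigwedge\fu\otimes F$.

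We have $\bigwedge^j\fu=\bigoplus S_\eta(V^1)\otimes S_{\eta^t}(V^0)^\vee$, where $\eta$ has size $j$ and at most $p$ columns. So the $V^1$-part of $F_1$ is some $S_\kappa\subset S_\eta\otimes S_\nu$. Write $\kappa=\eta_1+\nu_1$, where $\eta_1\supset\eta$ consists of the first $p$ columns of $\kappa$. We can take $F$ with $V^1$-part $S_{\nu_1}$. The weights of $F$ and $\cE^\vee$ have the same sum and bounded size. On their supports, $\rho$ is $N/2+O(1)$ for $V^1$ and $-N/2+O(1)$ for $V^0$. Hence
\[ c(\cE^\vee)-c(F)=2N(|\nu|-|\nu_1|)+O(1)=2N(|\eta_1|-|\eta|)+O(1). \]
This exceeds $1$ for large $N$, unless $\eta_1=\eta$. In that case the skew shape $\kappa/\eta$ is a translate of $\nu_1$, so $\nu_1=\nu$. Then $\eta$ has at least $b$ rows of length $p$, which forces $j=pb$ and $\kappa=\nu+(p^b)$. Now sum over the places and use the completeness of the metric. We find that the $L^2$ Laplacian is at least $1$ in degrees less than $gpb$, and that harmonic forms of degree $gpb$ have the stated type.

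\emph{Square integrability.} We claim that a smooth $\cE$-valued form of degree at most $gpb$ on a toroidal compactification is square integrable. Let $q_1,\dots,q_l$ be the boundary coordinates of a small chart, so that $l\leq gp^2$, and put $y=\sum_i|\log|q_i||$. Up to unitary flat twists, $V^1_\tau$ and $(V_\tau^0)^\vee$ are the summands of the Hodge bundle of an abelian scheme. The imaginary part of its period matrix is a combination of the $|\log|q_i||$ with non-zero positive semidefinite coefficients, plus a bounded term. So in a frame of the canonical extension, the eigenvalues of the Hodge metric are $\gg1$ and $\ll y$, and its determinant is $\gg y$.

Both $\cE$ and $\Omega^1(\log)=\bigoplus_\tau V^1_\tau\otimes(V^0_\tau)^\vee$ are built from boundedly many tensor factors of this bundle and its dual; here we use $\det V^1\cong(\det V^0)^{-1}$. So our form has squared norm $O(y^C)$, with $C$ independent of $N$. The square of the log canonical bundle is the $(N+p)$-th power of the determinant of the Hodge bundle. So the invariant volume form is $O(y^{-(N+p)/2})\prod_i|dq_i/q_i|^2$ times Lebesgue measure in the other coordinates. The claim follows for large $N$.

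\emph{Conclusion.} Represent a class of degree $j\leq gpb$ by a smooth form $f$ on the compactification. By the gap, $f=h+\bar\partial f_1$, where $h$ and $f_1$ are square integrable, $h$ is harmonic and $\bar\partial^*f_1=0$. Moreover $h=0$ if $j<gpb$. All derivatives of $f$ have moderate growth. The same holds for $h$ and $f_1$, by elliptic estimates on unit balls of the symmetric space, because the multiplicity with which such a ball maps to $X_V$ has moderate growth. By (C1), the forms $f$ and $h$ define the same class.
\end{proof}

\subsection{Two-step spaces}
Let $\V$ be two-step. Under the centre $T$ we have $\Theta_k=\sum_\xi\Theta_\xi$, where $\xi$ runs over the automorphic characters of $T$ with $\xi_\tau(u)=u^{k_\tau-\dim\V^1}$. The map $\Theta_\xi$ takes values in the theta lift of $\xi$. We use two results of Li on this lift. It is non-zero if $\dim\V\geq3$ and its archimedean component is non-zero \cite{Li92}. If the Witt index of $\V$ is at least $3$, it is irreducible and has multiplicity one in the space of automorphic forms \cite{Li97}.

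\begin{lemma}\label{lemma:nonzero}
If $\dim\V^0\geq3$, then $\Theta_\xi$ is non-zero in cohomology, for every $k\geq0$ and every $\xi$ as above.
\end{lemma}

\begin{proof}
Some form $f=\Theta_\xi(\varphi)$ is non-zero, which is enough if $d=0$. If $d>0$, then $\V^1=0$ and $\bar\fu$ kills $\C[z]$. So $\bar f$ is a holomorphic $d$-form with values in $\cE_k^\vee$. The boundary of the minimal compactification has codimension greater than $d$. By Bertini's theorem, there is a smooth projective subvariety $Y\subset X_\V$ of dimension $d$ on which $\bar f$ is non-zero. Then $\int_Yf\wedge\bar f\neq0$, so $f$ is not exact, by Stokes' theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}(a)]
Start with any $s$ and any maps for the lines. We first show that
\begin{equation}\label{eqn:scalar}
\sigma\Theta_\xi(\varphi)=c_\V(\xi)\,\Theta'_{\sigma\xi}(t\varphi)
\end{equation}
for a non-zero constant $c_\V(\xi)$. Call $(\V,\xi)$ \emph{stable} in either of the following cases:
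\begin{itemize}
\item $\V^{-1}=0$, $\dim\V^0\geq3$, and $\dim\V^1$ is large;
\item $\V^1=0$, $\dim\V^{-1}\geq3$, all $k_\tau\geq1$, and $\dim\V^0$ is large.
\end{itemize}
Here large means that Lemma \ref{lemma:low} applies to $\cE_k$. In the first case we take $(a,b)=(1,0)$. In the second we take $(a,b)=(0,1)$, after negating the form and shifting the grading, which does not change the complex variety.

In a stable case, the harmonic forms of degree $d$ generate copies of the archimedean theta lift. In the first case this holds because they are holomorphic of the right weight. In the second, by Lemma \ref{lemma:low}(ii), they take values in the same $\sK$-type as the kernel, and this type occurs once in $\bigwedge^d\fu\otimes\cE_k^\vee$. They also have the same Casimir eigenvalue. In a unitary representation, these two data determine $\sum_i\|\bar Z_iv\|^2/\|v\|^2$ for an orthonormal basis $(Z_i)$ of $\fu$. So their values $v$ are killed by $\bar\fu$, and generate the same lowest weight module. By Lemma \ref{lemma:low}(ii) and multiplicity one, there is at most one equivariant map from $\omega'_f$ to the $\sigma\xi$-part of $H^d(X'_\V,\cE'_k)$, up to a scalar. With Lemma \ref{lemma:nonzero}, this gives (\ref{eqn:scalar}) in the stable cases.

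Given any $(\V,\xi)$, choose a stable $(\V_1,\xi_1)$ such that $(\V\oplus\V_1,\xi\xi_1)$ is stable. Restrict (\ref{eqn:scalar}) for the sum to $X_\V\times X_{\V_1}$, and take the $(\xi,\xi_1)$-component. By (\ref{eqn:product}), the K\"unneth formula and Lemma \ref{lemma:nonzero}, we get (\ref{eqn:scalar}) for $(\V,\xi)$. The same argument gives
\begin{equation}\label{eqn:mult}
c_{\V_1\oplus\V_2}(\xi_1\xi_2)=c_{\V_1}(\xi_1)\,c_{\V_2}(\xi_2)
\end{equation}
whenever $\V_1\oplus\V_2$ is two-step and $\dim\V_i^0\geq3$.

Fix $\V_0$ of dimension $3$, concentrated in degree $0$. By (\ref{eqn:mult}), the function $c_{\V_0}(\xi)/c_{\V_0}(1)$ is multiplicative. So it extends to a homomorphism on the group of all automorphic characters of $T$. By Pontryagin duality, its restriction to the characters with $k=0$ is $\sigma(\xi(u))$ for some $u\in T(\A_{K,f})$. Replacing $s$ by $su$ and $t$ by $t\circ\omega(u)$, we get $c_{\V_0}(\xi)=c_{\V_0}\beta^k$ for some $\beta$.

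Now let $\dim\V^0\geq3$. Any two characters for $\V$ become equal after multiplication by suitable characters for $\V_0$. So (\ref{eqn:mult}) gives $c_\V(\xi)=c_\V\beta^k$, with $c_\V$ multiplicative in $\V$. Rescale the map for each line $\ell$ so that $c_{\ell\oplus\V_0}=c_{\V_0}$. Adding $\dim\V$ copies of $\V_0$ to $\V$, we see that $c_\V=1$. Finally, (\ref{eqn:law}) for an arbitrary two-step $\V$ follows by restriction from $\V\oplus\V_0$.
\end{proof}

\subsection{Descent from large spaces}

\begin{lemma}\label{lemma:large}
Theorem \ref{thm:kernel}(b) holds for $\Theta_{\lambda,\nu}$ if each $\nu_\tau$ has exactly $b$ non-zero parts and $q$ is large in terms of $p,a,b,\lambda,\nu$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:low}(i) and the K\"unneth formula, the difference of the two sides of (\ref{eqn:law}) lies in $H^d(X'_V)\otimes H^0(X'_W)$, with the appropriate coefficients. Restrict the second factor to the Shimura variety of the diagonal torus of $U(W)$. Then $V\otimes W$ splits into the two-step spaces $V\otimes\ell$, for the basis lines $\ell$ of $W$. By (\ref{eqn:product}) and part (a), the difference restricts to zero. This holds for all $\varphi$, so by equivariance the difference vanishes at all Hecke translates of the base point of $X'_W$. These are dense.
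\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kernel}(b)]
Fix $\lambda$, $\nu$ and $\varphi$. We enlarge both $V$ and $W$. Enlarging $V$ makes Lemma \ref{lemma:large} available, but it uses theta functions on $X_W$ which vanish at the boundary. Enlarging $W$ makes this boundary negligible.

\emph{Step 1: enlarging $W$.} Let $\ell_0$ be a line of degree $0$. The sections $\Theta_0^{V\otimes\ell_0}(\cdot)$ on $X_V$ include the pull-backs of all Riemann theta constants with rational characteristics. These have no common zero on the Satake compactification \cite{Ig}. So we can choose vectors $\varphi_j$, indexed by a finite set $B$, whose sections have no common zero on the compactification of $X_V$. Put $W_j=\ell_0^{\oplus(d+2)}$, and attach the vector $\varphi_j^{\otimes(d+2)}$ to $V\otimes W_j$. For $J_2\subset B$, let $W_{J_2}=W\oplus\bigoplus_{j\in J_2}W_j$.

\emph{Step 2: enlarging $V$.} Let $\ell_1$ be a line of degree $1$. For $i$ in a finite set $A$, put $V_i=\ell_1^{\oplus b}\oplus\ell_1^{\oplus N}$, and define $V_{J_1}$ for $J_1\subset A$ as above. Let $D_i$ be the product over $\tau$ of the determinants of the $b\times b$ matrices of variables $z$ belonging to $\ell_1^{\oplus b}\otimes W^{-1}\subset V_i\otimes W$. Attach a vector of $\omega_f$ to each basis line of $V_i\otimes W_B$. For $I_2\subset J_2\subset B$, evaluate the kernel of $V_i\otimes W_{J_2}$ at $D_i$, with the tori of all lines outside $W_{I_2}$ held at their base points. This gives a holomorphic section $u_i$ of a line bundle on $X_{W_{I_2}}$.

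We choose $A$ and the vectors, independently of $N$, so that for each pair $I_2\subset J_2$ the $u_i$ have no common zero on the open variety. This is possible for the following reason. In the Schr\"odinger model, the theta series of a non-zero archimedean vector is non-zero for a finite vector with sufficiently small support. So at any given point, some pure tensor gives a non-zero value. By noetherianity, we get a finite family of sections $u$ without common zero for the summand $\ell_1^{\oplus b}$, and a finite family of sections $\tilde u$ for a single line $\ell_1$. We take all products $u\tilde u^N$, and then the union of these families over the pairs $I_2\subset J_2$. Finally, we take $N$ so large that Lemmas \ref{lemma:low} and \ref{lemma:large} apply to the finitely many weights which occur below.

\emph{Step 3: a diagram.} For $I_1\subset J_1\subset A$ and $I_2\subset J_2\subset B$, consider the variety $X_{V_{I_1}}\times X_{W_{I_2}}$. It maps to $X_{V_{J_1}}\times X_{W_{J_2}}$, with the remaining lines held at their base points. Put
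\[ R=R_{\lambda,\nu+|I_1|}(V_{I_1},W_{I_2})\cdot\prod_{i\in J_1\setminus I_1}D_i\ \subset\ R_{\lambda,\nu+|J_1|}(V_{J_1},W_{J_2}), \]
where $\nu$ is regarded as a weight of $\GL_b$. Let $C(I_1,J_1;I_2,J_2)$ be the Dolbeault complex of $R^\vee\otimes\det(V_{J_1}\otimes W_{J_2})^1$ on this variety. The kernel of $V_{J_1}\otimes W_{J_2}$, formed with $\varphi$ and the attached vectors, restricts to a $d$-cocycle in it.

Shrinking $I_1$ or $I_2$ gives a restriction map of complexes. Adding $i$ to $J_1$ gives multiplication by $u_i$. Adding $j$ to $J_2$ gives multiplication by the holomorphic section $\Theta_0^{V_{J_1}\otimes W_j}$. By (\ref{eqn:product}), these maps commute and take our cocycles to one another.

For any finite diagram of these complexes, let $\HH^\bullet$ be the cohomology of its homotopy limit. The compatible cocycles define a class in $\HH^d$. All the maps are algebraic, so by (C1) and GAGA, $\HH^\bullet$ is also computed by Zariski cochains. Thus $\sigma$ maps it naturally to the group $\HH^\bullet$ of the conjugate diagram. By part (a), applied to the holomorphic multipliers, the conjugate diagram is the one built from the kernels $\beta^k\Theta'_k\circ t$ and the conjugates of the base points. So it carries its own class. We call a diagram \emph{good} if $\sigma$ takes the first class to the second. Goodness passes forward along any map of diagrams made from the maps above, and backward along one which is injective on $\HH^d$. We must show that $C(\emptyset,\emptyset;\emptyset,\emptyset)$ is good.

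\emph{Step 4: the descent.} Let $\cP_A$ be the poset of pairs $\emptyset\neq I_1\subset J_1\subset A$, with arrows shrinking $I_1$ and enlarging $J_1$. Define $\cP_B$ in the same way. On $\cP_A\times\cP_B$, no complex has cohomology below degree $d$, by Lemma \ref{lemma:low}(i). So $\HH^d$ injects into the product of the groups $H^d$ at the vertices. Each vertex is a restriction of $C(J_1,J_1;J_2,J_2)$, which is good by Lemma \ref{lemma:large}. Hence the diagram on $\cP_A\times\cP_B$ is good.

Consider the maps
\[ C(I_1,J_1;I_2,J_2)\longrightarrow C(\emptyset,J_1;I_2,J_2)\longleftarrow C(\emptyset,\emptyset;I_2,J_2). \]
The first two diagrams are indexed by $\cP_A\times\cP_B$ and the third by $\cP_B$. The middle one is good, and it does not depend on $I_1$. So its homotopy limit over $\cP_A$ equals that over the non-empty $J_1\subset A$, because the pairs contained in a given non-empty set form a contractible poset (a subdivided simplex). For fixed $(I_2,J_2)$, the homotopy fibre of the right-hand map is therefore the total complex of the cube $J_1\mapsto C(\emptyset,J_1;I_2,J_2)$. This computes the hypercohomology of the Koszul complex of the $u_i$, tensored with a vector bundle and placed in degrees $\geq0$. The Koszul complex is exact on the open variety $X_{W_{I_2}}$, whose boundary has codimension greater than $d+1$ since $I_2\neq\emptyset$. By (C2) and the K\"unneth formula, the fibre has no cohomology in degrees $\leq d$. The same then holds for its homotopy limit over $\cP_B$. So the right-hand map is injective on $\HH^d$, and the third diagram is good.

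Now repeat the argument with
\[ C(\emptyset,\emptyset;I_2,J_2)\longrightarrow C(\emptyset,\emptyset;\emptyset,J_2)\longleftarrow C(\emptyset,\emptyset;\emptyset,\emptyset). \]
By Step 1, this time the Koszul complex is exact on the whole compactification. So the right-hand map is bijective on $\HH^d$, and $C(\emptyset,\emptyset;\emptyset,\emptyset)$ is good.
\end{proof}

\section{Critical values of automorphic $L$-functions}\label{sec:values}

\subsection{Limits of discrete series}\label{ssec:lds}
Fix $n\geq2$, a CM type $\Phi$ and $s_0\in\frac12\Z$ with $s_0\geq1$. For each $\tau\in\Phi$, fix numbers
\[ a_{\tau,1},\dots,a_{\tau,n}\in s_0+\Z_{\geq0}, \]
among which no value occurs more than twice. Put
\[ p=\lceil n/2\rceil,\quad q=\lfloor n/2\rfloor,\quad r=2s_0-1,\quad b=q+r,\quad m=n+r. \]
Let $V$ be the graded space with matrix $\mathrm{diag}(1_p,-1_q)$ and degrees $0,1$, so that $U(V)$ is quasi-split. Let $W$ be any hermitian space of signature $(p,b)$ at all real places. By Landherr's theorem, it has a basis making it a graded space with degrees $0,-1$.

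At each $\tau$, distribute the integers $a_{\tau,i}-s_0$ into two sequences $A_1>\dots>A_p\geq0$ and $B_1>\dots>B_q\geq0$. Put
\[ \lambda_i=A_i-(p-i),\qquad\nu_j=B_j-(q-j),\qquad Y=\{(i,j):B_j>A_i\}. \]
Define bundles $\cE$ on $X_V$ and $\cG$ on $X_W$ by
\begin{align*}
\cE^\vee&=S_\lambda(V^0)\otimes S_\nu(V^1)\otimes(\det V^1)^{-p},\\
\cG^\vee&=S_\lambda(W^0)\otimes S_\nu(W^{-1})\otimes(\det W^0)^{-q}.
\end{align*}
Let $\cE^*$ and $\cG^*$ be their Serre duals. We have the kernel
\[ \Theta(\varphi)=\Theta_{\lambda,\nu}(\varphi)\in H^{gpb}(X_V\times X_W,\cE\boxtimes\cG). \]
Now negate all the degrees, and replace $(\Phi,\mu,\delta)$ by $(\bar\Phi,\mu^{-1},-\delta)$. This preserves the Shimura varieties and the isomorphisms of (C3), exchanges the roles of $V$ and $W$, and replaces $\omega$ by $\bar\omega$. The canonical bundles are $(\det V^1)^p(\det V^0)^{-q}$ and $(\det W^0)^b(\det W^{-1})^{-p}$. So the component $(\lambda+r,\nu)$ of the new kernel is a class
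\[ \Theta^*(\varphi^*)\in H^{gpq}(X_V\times X_W,\cE^*\boxtimes\cG^*)\qquad(\varphi^*\in\bar\omega_f). \]

Let $E_{ji}\in\fu_\tau$ send the $i$-th basis vector of $V^0$ to the $j$-th of $V^1$. Let $\pi_\tau$ be the discrete series, or non-degenerate limit of discrete series, with Harish-Chandra parameter $A_i-\frac{n-1}2$ on $V^0$ and $B_j-\frac{n-1}2$ on $V^1$, for the chamber in which the root of $E_{ji}$ is positive exactly when $(i,j)\in Y$. Its minimal $\sK$-type $F$ is generated in $\bigwedge\fu_\tau\otimes\cE^\vee$ by the product of
\[ Z_Y=\bigwedge_{(i,j)\in Y}E_{ji} \]
with a highest weight vector. The $\bar\partial$-cohomology of $\pi_\tau$ with coefficients in $\cE$ is one-dimensional, lies in degree $|Y|$, and is carried by $F$. The other tempered representations with such cohomology belong to the other chambers for the same parameter (\cite[\S3]{H90}, \cite[\S3]{BHR}). Their cohomology lies in higher degree, because $Y$ contains no pair with $A_i=B_j$.

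Call a cuspidal representation $\pi$ of $U(V)$ \emph{relevant} if its archimedean component is $\bigotimes\pi_\tau$ and its base change is $\Sigma\otimes\mu^m$, where $\Sigma$ is an isobaric sum of distinct conjugate self-dual cuspidal representations. The parameter of $\Sigma$ at $\tau\in\Phi$ is then $\bigoplus_i(z/\bar z)^{a_{\tau,i}}$. By \cite{JS}, the local exponents of $\Sigma$ are less than $1/2$, and $L^S(s_0,\Sigma)$ is finite and non-zero; note that no summand of $\Sigma$ is trivial. We identify vectors $x\in\pi_f$ and $x^*\in\bar\pi_f$ with cuspidal classes for $\cE$ and $\cE^*$. We write $\langle\cdot,\cdot\rangle$ for the algebraic Serre pairing on interior cohomology.

\begin{lemma}\label{lemma:conj}
Let $\pi$ be relevant and $\sigma\in\Aut(\C)$. There is a representation ${}^\sigma\pi$, relevant for $\sigma\Phi$, $\mu'$ and the transported numbers $a_{\tau,i}$, such that $\sigma$ takes the classes of $\pi$ and $\bar\pi$ to those of ${}^\sigma\pi$ and its complex conjugate. This holds for both canonical and subcanonical extensions. At almost all places, the Satake parameters of ${}^\sigma\Sigma\|\cdot\|^{s_0}$ are the conjugates of those of $\Sigma\|\cdot\|^{s_0}$.
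\end{lemma}

\begin{proof}
The conjugate classes are interior, so by (C1) their system of Hecke eigenvalues occurs in the discrete spectrum. It therefore has a parameter in the sense of \cite{Mok}. Genericity of unramified representations of $\GL_n$ is preserved by $\sigma$, so this parameter is a sum of distinct conjugate self-dual cuspidal representations. By \cite{JS}, the system does not come from a proper Levi subgroup. So all automorphic forms in its generalized eigenspace are cuspidal. By (C1), the generalized eigenspace in cohomology is a space of cuspidal harmonic forms. By Serre duality, the same holds for the subcanonical extension.

The archimedean components which occur are tempered, by Clozel's purity lemma \cite[Lemme 4.9]{Cl}. Since $\sigma$ preserves the degree $\sum_\tau|Y|$, which is the least possible, they are the prescribed ones. The conjugate of $\bar\pi$ is dual to ${}^\sigma\pi$, so it is its complex conjugate, by multiplicity one \cite{Mok}. The last assertion follows from the rationality of the Satake isomorphism, since $s_0\equiv\frac{n-1}2+\frac m2$ modulo $\Z$.
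\end{proof}

\subsection{The inner product formula}
Contracting the kernels with cuspidal classes on $X_V$, we get classes
\[ \theta(\varphi,x^*)\in H^\bullet(X_W,\cG),\qquad\theta^*(\varphi^*,x)\in H^\bullet(X_W,\cG^*) \]
in complementary degrees. They are represented by the usual theta lifts. Let $S$ be a finite set of finite places outside which all the data are unramified. Using a rational Haar measure, put
\[ Z_S(\varphi,\varphi^*,x^*,x)=\int_{U(V)(K_S)}\langle\omega(h)\varphi,\varphi^*\rangle\,\langle hx^*,x\rangle\,dh. \]
This converges absolutely, since the exponents of $\pi$ are less than $s_0$.

\begin{prop}\label{prop:rallis}
For relevant $\pi$, the two lifts are cuspidal, and
\[ \langle\theta(\varphi,x^*),\theta^*(\varphi^*,x)\rangle=C_S\,L^S(s_0,\Sigma)\,Z_S(\varphi,\varphi^*,x^*,x), \]
where $C_S$ is non-zero and independent of $\pi$.
\end{prop}

\begin{proof}
Relative to the weight $\det^{-b}$ of the vacuum, all $p$ entries of the highest weight of $F$ on $V^0$ are at least $b-q>0$. For a smaller space in the Witt tower of $W$, the Fock model contains only types with fewer than $p$ positive entries. So the lifts to these spaces vanish, and our lifts are cuspidal by the tower property.

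The Rallis inner product formula now applies (\cite{GQT} for $m\leq2n$, and \cite{Li92} for $m>2n$). It says that the Petersson product of two lifts is $L^S(s_0,\Sigma)$ times the integrals of matrix coefficients at $S$ and at infinity, times a non-zero constant independent of $\pi$. It remains to show that the archimedean factor for our cocycles is non-zero. We work at one place.

Let $E'_{il}$ send the $l$-th basis vector of $W^{-1}$ to the $i$-th of $W^0$. Let $Z'$ be the wedge product of the $E'_{il}$ over the complement of $Y$ in $\{1,\dots,p\}\times\{1,\dots,b\}$. Both $Z_Y$ and $Z'$ are highest weight vectors. Their weights have multiplicity one in the exterior algebras, since a Young diagram is determined among $0$--$1$ matrices by its row and column sums. Hence $F$ occurs once in $\bigwedge\fu_V\otimes\cE^\vee$. Likewise, the type $F'$ generated by $Z'$ and a highest weight vector occurs once in $\bigwedge\fu_W\otimes\cG^\vee$.

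The polynomial $\alpha(Z_Y\wedge Z')$ is a determinant whose columns are indexed by the basis vectors $(i,l)$ of $V^0\otimes W^{-1}$. Specialize the variables of $V^0\otimes W^0$ to the matrix $1_p$, and those of $V^1\otimes W^{-1}$ to $(1_q\ 0)$. The row of $E_{ji}$ then has a single $1$, in column $(i,j)$, and the row of $E'_{il}$ has a single $1$, in column $(i,l)$. This is a permutation matrix, so $\alpha(Z_Y\wedge Z')\neq0$. Thus the cocycle of $\Theta$ maps $F\boxtimes F'$ isomorphically onto the $F$-isotypic part of $\C[z]$. The same computation, with the complementary wedge products and lowest weight vectors, shows that the cocycle of $\Theta^*$ is non-zero on $F^\vee\boxtimes F'^\vee$.

By these multiplicity one statements, the archimedean factor is a non-zero multiple of
\[ \int_{U(p,q)}\langle(\omega\otimes\bar\pi_\tau)(h)v,v\rangle\,dh,\qquad0\neq v\in(\C[z]\otimes F^\vee)^{U(p)\times U(q)}\cong F'. \]
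By the Cartan decomposition, it suffices to show that the integrand is positive for $h$ in the identity component of a maximal split torus. Such an $h$ mixes each variable $z$ with at most one variable $x$ or $y$. The compression of $\omega(h)$ to $\C[z]$ therefore multiplies each monomial by a product of factors $(\cosh t)^{-j-1}$, and is positive definite. The compression of $\bar\pi_\tau(h)$ to its minimal $\sK$-type is also positive definite. For discrete series this is due to Flensted-Jensen, and for their limits it is a case of Sun's positivity theorem \cite{Sun07,Sun09}. The tensor product of the two compressions is positive definite, as required.
\end{proof}

\subsection{Local choices}
At a finite place $v$, the local factor of $Z_S$ is non-zero if and only if $\pi_v$ has a non-zero theta lift to $W_v$ (\cite[\S11]{GQT}, \cite{Ya}). This always holds at split places, and at places where all the data are unramified. At a non-split place there are two spaces of dimension $m$, and the first occurrence indices in their towers add up to $2n+2$ \cite{SZ}. Since $m>n$, the representation $\pi_v$ lifts to at least one of them.

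\begin{lemma}\label{lemma:choices}
Let $\Sigma$ be a conjugate self-dual cuspidal representation of sign $(-1)^{2s_0}$, with parameter $\bigoplus_i(z/\bar z)^{a_{\tau,i}}$ at each $\tau\in\Phi$. There exist $W$ and relevant representations $\pi$ and $\pi_0$, attached to $\Sigma$ and to a sum of characters $\Sigma_0=\eta_1\boxplus\dots\boxplus\eta_n$, which have the same central character and lift to $W_v$ at every finite place.
\end{lemma}

\begin{proof}
The representation $\Sigma\otimes\mu^m$ is cuspidal of sign $(-1)^{n-1}$. By Mok's multiplicity formula, every member of its global packet occurs in the discrete spectrum of $U(V)$. It is cuspidal, being tempered at infinity. So we may choose the local components freely, taking them unramified almost everywhere.

Suppose that $m\geq n+2$. Take any relevant $\pi$ in the packet, and choose spaces $W_v$ to which it lifts, unramified almost everywhere. At an inert place where all the data are unramified, $\pi_v$ does not occur in any dimension $m_0\leq n-2$. Otherwise, by \cite{K86}, it would have the exponent $(n-m_0-1)/2\geq1/2$. So it lifts to both spaces of dimension $m$. We use one such place to make the $W_v$ come from a global space.

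Suppose that $m=n+1$, and take $W$ with matrix $\mathrm{diag}(1_p,-1_b)$. Let $v$ be non-split, and let $c\in K_v^\times$ not be a norm. Note that $cV_v\otimes W_v=V_v\otimes cW_v$, where $c$ scales the form. If $n$ is even, any member of the local packet lifts to $W_v$ or to $cW_v$. In the second case, we transport it by an isometry $cV_v\cong V_v$, which preserves the packet. If $n$ is odd, some member of the packet for $V_v$ or $cV_v$ lifts to the split space $W_v$, by \cite[Theorem 4.4]{GI}. Since $cW_v\cong W_v$, we may take it on $V_v$. This gives $\pi$ and $W$ in all cases.

Let $S_0$ be a non-empty finite set of non-split finite places, containing those where any of the data are ramified. Choose conjugate self-dual characters $\eta_i$ of sign $(-1)^{2s_0}$, with $\eta_{i,\tau}=(z/\bar z)^{a_{\tau,i}}$, whose product is the central character of $\Sigma$. We require them to be distinct and non-trivial at each place of $S_0$, and unramified at the other non-split finite places. This is possible because such characters form a torsor under the automorphic characters of $T$, and the compact group $\prod_{v\text{ non-split}}T(K_v)$ embeds in $T(K)\backslash T(\A_K)$. One chooses $\eta_1,\dots,\eta_{n-1}$ in general position at $S_0$, and these determine $\eta_n$.

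For $v\in S_0$, the tempered parameter $\bigoplus\eta_{i,v}\mu_v^m$ has trivial monodromy and does not contain $\mu_v^m$. By \cite[Theorem 4.1]{AG}, no member of its packet occurs in dimension less than $n$. So every member lifts to both spaces of dimension $m$. At such a place, the global component group maps isomorphically to the local one. So we can choose the component at one place of $S_0$ to satisfy the multiplicity formula. This gives $\pi_0$.
\end{proof}

\subsection{The main formula for critical values}

\begin{prop}\label{prop:ratio}
Let $\Sigma$ and $\Sigma_0$ be as in Lemma \ref{lemma:choices}. For every $\sigma\in\Aut(\C)$ and large $S$,
\[ \sigma\left(\frac{L^S(s_0,\Sigma)}{L^S(s_0,\Sigma_0)}\right)=\frac{L^S(s_0,{}^\sigma\Sigma)}{L^S(s_0,{}^\sigma\Sigma_0)}. \]
\end{prop}

\begin{proof}
Unramified Euler factors are equivariant, so we may enlarge $S$ in terms of $\sigma$. Apply Theorem \ref{thm:kernel} to the two kernels, with $\delta'$ and $-\delta'$. After absorbing the constants, we get maps $t$ and $t^*$, of types $s$ and $s^*$, such that
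\[ \sigma\theta(\varphi,x^*)=\theta'(t\varphi,\sigma x^*),\qquad\sigma\theta^*(\varphi^*,x)=\theta^{*\prime}(t^*\varphi^*,\sigma x). \]
Put $u=s/s^*\in T(\A_{K,f})$. The Heisenberg invariant pairing is unique up to a scalar, so
\[ \langle t\varphi,t^*\varphi^*\rangle=c\,\sigma\langle\omega(u)\varphi,\varphi^*\rangle \]
for a constant $c\neq0$.

We can move $\sigma$ through the integral $Z_S$. Indeed, each local factor is a value of a doubling zeta integral. The latter is a power series in one variable which represents a rational function (see \cite{Ya}). Its coefficients are integrals over compact sets, hence finite sums. At our point the series converges absolutely for both $\pi$ and ${}^\sigma\pi$. Writing $\omega_\pi$ for the central character, we get
\[ Z'_S(t\varphi,t^*\varphi^*,\sigma x^*,\sigma x)=c\,\sigma\big(\omega_\pi(u)\,Z_S(\varphi,\varphi^*,x^*,x)\big). \]

The Serre pairing commutes with $\sigma$. Apply Proposition \ref{prop:rallis} to $\pi$ and, by Lemma \ref{lemma:conj}, to ${}^\sigma\pi$, using data with $Z_S\neq0$. This gives
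\[ \sigma(C_S)\,\sigma\big(L^S(s_0,\Sigma)\big)=c\,C'_S\,\sigma(\omega_\pi(u))\,L^S(s_0,{}^\sigma\Sigma). \]
The same formula holds for $\pi_0$, with the same $C_S$, $C'_S$, $c$, $u$ and central character. Dividing one by the other proves the proposition.
\end{proof}

\section{The main theorems}\label{sec:main}

\subsection{Weakly regular automorphic realizations}

\begin{dfn}\label{dfn:aut}
Let $N$ be a weakly regular realization over $L$, of rank $n$ and weight $w$. We call $N$ \emph{automorphic} if there is a cuspidal representation $\Sigma$ of $\GL_n(\A_L)$ such that:
\begin{itemize}
\item $\Sigma$ is conjugate self-dual of sign $(-1)^w$;
\item its parameter at each $\tau\in J_L$ is $\bigoplus_i(z/\bar z)^{w/2-p_i(\tau)}$;
\item $L_v(N,s)_1=L_v(s-w/2,\Sigma)$ for almost all $v$.
\end{itemize}
We call $N$ \emph{potentially automorphic} if there is a finite, totally real Galois extension $K'/K$ such that $N_{LK_1}$ is automorphic for every intermediate field $K_1$ with $\Gal(K'/K_1)$ solvable. A realization $M$ over $K$ is \emph{potentially automorphic over $L$} if $M_L$ is potentially automorphic.
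\end{dfn}

\begin{rem}
The condition on the sign is automatic if some Hodge number is simple. Indeed, the archimedean parameters have the same sign as $\Sigma$ \cite{Mok}, the character $(z/\bar z)^a$ has sign $(-1)^{2a}$, and summands of the opposite sign have even multiplicity. Automorphy over the fields $K_1$ is normally obtained from automorphy over $K'$ by solvable descent, as in \cite[4.4]{BG}. In particular, the realizations in \cite[Theorem 4.4.1]{BG} satisfy our definition.
\end{rem}

Let $N$ be potentially automorphic and extremal of type $\Phi$. The determinant of its $\lambda$-adic realization is locally algebraic, since it is so over $LK'$. So it comes from an algebraic Hecke character $\omega_N$ with values in $E$, of infinity type $(\sum_ip_i(\tau))_\tau$. Put
\[ \Delta(N)=\delta_\Phi\big(\det N\otimes[\omega_N]^{-1}\big). \]
A \emph{model} of $N$ is a realization $N_0=\bigoplus_{i=1}^n[\chi_i]$, with coefficients in an extension of $E$, which has the same weight and Hodge numbers as $N$ and satisfies $\prod\chi_i=\omega_N$. Models exist: choose $\chi_1,\dots,\chi_{n-1}$ with the required infinity types, and solve for $\chi_n$. Deligne's conjecture holds for each $[\chi_i]$ by \cite{Bl}, and the critical values to the right of the centre are non-zero. For such $k$, Lemma \ref{lemma:period} gives, after enlarging $E$,
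\begin{equation}\label{eqn:model}
L^S(N_0,k)\sim_Ec^+(N_0(k))\sim_E\Delta(N)^{-1}c^+(N(k)).
\end{equation}

\subsection{Deligne's conjecture: the automorphic case}

\begin{thm}\label{thm:aut}
Let $N$ be a weakly regular, automorphic, extremal realization over $L$ of weight $w$. Let $k>(w+1)/2$ be a critical integer. Then, for large $S$, all components of $L^S(N,k)$ are finite and non-zero, and
\[ L^S(N,k)\sim_E\Delta(N)^{-1}c^+(N(k)). \]
\end{thm}

\begin{proof}
By (\ref{eqn:model}), it is enough to prove that $L^S(N,k)\sim_EL^S(N_0,k)$ for one model $N_0$. This is clear if $n=1$. Otherwise, put $s_0=k-w/2\geq1$ and $a_{\tau,i}=w/2-p_i(\tau)$. By (\ref{eqn:crit}),
\[ a_{\tau,i}-s_0=w-p_i(\tau)-k\in\Z_{\geq0}\qquad(\tau\in\Phi). \]
So we are in the situation of Lemma \ref{lemma:choices}, and the characters $\chi_i=\eta_i\|\cdot\|^{-w/2}$ define a model $N_0$. Let $\sigma\in\Aut(\C)$ restrict to $\phi\in J_E$. By Lemma \ref{lemma:conj}, we have $L^S(N,s+k)_\phi=L^S(s+s_0,{}^\sigma\Sigma)$, and similarly for $N_0$. Proposition \ref{prop:ratio} then says that the quotient $Q=L^S(N,k)/L^S(N_0,k)$ satisfies $\sigma(Q_1)=Q_\phi$ for all $\sigma$. This means that $Q\in E^\times$.
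\end{proof}

\subsection{Deligne's conjecture: the potentially automorphic case}

\begin{thm}\label{thm:pot}
Theorem \ref{thm:aut} holds for every weakly regular, potentially automorphic, extremal realization $N$ over $L$. In particular, Deligne's conjecture holds for $L^S(N,k)$ if and only if $\Delta(N)\sim_E1$.
\end{thm}

\begin{proof}
By the Brauer--Solomon theorem, the trivial character of $\Gal(K'/K)$ is a sum $\sum_jn_j\operatorname{Ind}1$ of characters induced from solvable subgroups $\Gal(K'/K_j)$, with $n_j\in\Z$. Put $L_j=LK_j$, and let $N_0$ be a model of $N$. Then $N_{L_j}$ is automorphic and extremal, $k$ is critical for it, and $(N_0)_{L_j}$ is a model of it. By Theorem \ref{thm:aut} and (\ref{eqn:model}) over each $L_j$,
\[ L^S(N,k)=\prod_jL^S(N_{L_j},k)^{n_j}\sim_E\prod_jL^S((N_0)_{L_j},k)^{n_j}=L^S(N_0,k), \]
and all the factors are finite and non-zero. We conclude by (\ref{eqn:model}) over $L$.
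\end{proof}

Now let $M$ be a realization over $K$ which is potentially automorphic over $L$. Let $\omega$ be the Hecke character of $K$ giving the Galois action on $\det M$, and put $R=\det M\otimes[\omega]^{-1}$. Define $\Delta(M)$ as the product of the periods of $R$ at the real places of $K$, computed with one $E\otimes K$-basis of $R_{\dR}$.

\begin{coro}\label{coro:K}
The theorem of the Introduction holds. If $M$ has an alternating polarization, then $\Delta(M)\sim_E1$. If $M$ has a symmetric polarization, then $\Delta(M)^2\sim_E1$.
\end{coro}

\begin{proof}
Put $N=M_L\otimes_E[\chi]$, so that $M(\chi)=\Res_{L/K}N$. By hypothesis (1), the character $\chi\|\cdot\|^{w(\chi)/2}$ is conjugate self-dual. Its sign is $(-1)^{w(\chi)}$, as one sees at a real place. So $N$ is potentially automorphic. Its Hodge numbers are $p_i(\tau)+n_\tau$, and hypothesis (2) says that it is extremal of type $\{\tau:n_\tau<n_{\bar\tau}\}$. We have $\det N\otimes[\omega_N]^{-1}=R_L$. The Galois action on $R$ is trivial, so $F_\infty$ acts trivially on its Betti realizations, and $\Delta(N)\sim_E\Delta(M)$. Now apply Theorem \ref{thm:pot}.

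An alternating polarization identifies $\det M$ with a Tate realization by the Pfaffian, so $R$ is trivial. Any polarization identifies $(\det M)^{\otimes2}$ with a Tate realization, so $R^{\otimes2}$ is trivial.
\end{proof}

\begin{rem}
The characters $\chi=\psi^2(\psi_0\circ N_{L/K})^{-1}$ of \cite{BG} equal $\psi/\psi^\iota$ times a power of the norm, so they satisfy (1). For odd $n$ we have $\Delta(M)\sim_E\delta(M)/\delta([\omega])$. So, when $\omega$ is a power of the norm, the condition $\Delta(M)\sim_E1$ is the Galois equivariant form of \cite[Hypothesis 4.3.1]{BG}. For motives, it is predicted by Deligne's conjecture on motives of rank one \cite[\S8]{De}. The Euler factors at $S$ lie in $E^\times$ whenever they are finite at $k$, and they can then be restored.
\end{rem}

\section{Remarks about abelian surfaces and the remaining cases}\label{sec:remarks}

\subsection{Abelian surfaces}

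\begin{coro}\label{coro:surfaces}
Let $A$ be an abelian surface over $K$ with $\End(A_{\bar K})=\Z$, and let $L/K$ be any CM extension. Let $\chi$ be an algebraic Hecke character of $L$ such that $\chi\chi^\iota$ is a power of the norm and $n_\tau\neq n_{\bar\tau}$ for all $\tau$. Then Deligne's conjecture holds for $H^1(A)\otimes\Res_{L/K}[\chi]$, with coefficients in $\Q(\chi)$, at every critical integer to the right of the centre.
\end{coro}

\begin{proof}
The Hodge numbers of $M=H^1(A)$ are $1,1,0,0$, and its polarization is alternating. By Faltings' theorem, its $\ell$-adic realizations are absolutely irreducible on every open subgroup. By \cite[\S9]{BCGP} and solvable descent, there is a totally real Galois extension $K'/K$ such that $M_{K_1}$ comes from a cuspidal representation of $\GL_4$ of symplectic type, with the expected archimedean parameters, whenever $\Gal(K'/K_1)$ is solvable. Its base change to $LK_1$ is cuspidal by irreducibility, and has sign $-1$. So $M$ is potentially automorphic over $L$. If $|n_\tau-n_{\bar\tau}|=1$ for some $\tau$, there are no critical integers. Otherwise Corollary \ref{coro:K} applies. The bad Euler factors have no poles to the right of the centre.
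\end{proof}

\subsection{What is not proved}\label{ssec:left}
The full conjecture for $M(\chi)$ asks for more. The critical integers to the left of the centre follow from our results and \cite[\S5]{De}, whenever $M(\chi)$ has the expected functional equation and $\det M\cong[\omega]$. At the centre, the factors in the Brauer product may vanish, and our argument does not even give holomorphy. We also do not treat characters which fail (1) or (2), or motives with a Hodge number of multiplicity three or more.

\begin{thebibliography}{99}

\bibitem{AG} H. Atobe and W. T. Gan, \emph{Local theta correspondence of tempered representations and Langlands parameters}, Invent. Math. 210 (2017).

\bibitem{AGIKMS} H. Atobe, W. T. Gan, A. Ichino, T. Kaletha, A. M\'inguez and S. W. Shin, \emph{Local intertwining relations and co-tempered $A$-parameters of classical groups}, arXiv:2410.13504.

\bibitem{BG} D. Barrera Salazar and L. Guerberoff, \emph{On critical values of $L$-functions of potentially automorphic motives}, arXiv:1605.02668.

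\bibitem{BMM} N. Bergeron, J. Millson and C. Moeglin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. 216 (2016).

\bibitem{Bl} D. Blasius, \emph{On the critical values of Hecke $L$-series}, Ann. of Math. 124 (1986).

\bibitem{BHR} D. Blasius, M. Harris and D. Ramakrishnan, \emph{Coherent cohomology, limits of discrete series, and Galois conjugation}, Duke Math. J. 73 (1994).

\bibitem{Bo} A. Borel, \emph{Stable real cohomology of arithmetic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 7 (1974).

\bibitem{BCGP} G. Boxer, F. Calegari, T. Gee and V. Pilloni, \emph{Abelian surfaces over totally real fields are potentially modular}, Publ. Math. IH\'ES 134 (2021).

\bibitem{Ch} S.-Y. Chen, \emph{Algebraicity of ratios of Rankin--Selberg $L$-functions and applications to Deligne's conjecture}, arXiv:2205.15382.

\bibitem{Cl} L. Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

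\bibitem{De} P. Deligne, \emph{Valeurs de fonctions $L$ et p\'eriodes d'int\'egrales}, Proc. Sympos. Pure Math. 33, Part 2 (1979).

\bibitem{GI} W. T. Gan and A. Ichino, \emph{The Gross--Prasad conjecture and local theta correspondence}, Invent. Math. 206 (2016).

\bibitem{GQT} W. T. Gan, Y. Qiu and S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014).

\bibitem{GHL} H. Grobner, M. Harris and J. Lin, \emph{Factorization of periods, construction of automorphic motives and Deligne's conjecture over CM-fields}, arXiv:2509.02303.

\bibitem{Gu} L. Guerberoff, \emph{Period relations for automorphic forms on unitary groups and critical values of $L$-functions}, Doc. Math. 21 (2016).

\bibitem{GL} L. Guerberoff and J. Lin, \emph{Galois equivariance of critical values of $L$-functions for unitary groups}, arXiv:1612.09590.

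\bibitem{H90} M. Harris, \emph{Automorphic forms of $\bar\partial$-cohomology type as coherent cohomology classes}, J. Differential Geom. 32 (1990).

\bibitem{H97} M. Harris, \emph{$L$-functions and periods of polarized regular motives}, J. Reine Angew. Math. 483 (1997).

\bibitem{H99} M. Harris, \emph{Cohomological automorphic forms on unitary groups, I: rationality of the theta correspondence}, Proc. Sympos. Pure Math. 66, Part 2 (1999).

\bibitem{Ig} J. Igusa, \emph{On the graded ring of theta-constants}, Amer. J. Math. 86 (1964).

\bibitem{JS} H. Jacquet and J. Shalika, \emph{A non-vanishing theorem for zeta functions of $\GL_n$}, Invent. Math. 38 (1976); \emph{On Euler products and the classification of automorphic representations, I, II}, Amer. J. Math. 103 (1981).

\bibitem{Ja} F. Januszewski, \emph{The archimedean Ichino--Ikeda constant for $U(n-1,1)\supset U(n-2,1)$ and period relations of Grobner, Harris and Lin}, arXiv:2611.39944.

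\bibitem{K86} S. Kudla, \emph{On the local theta-correspondence}, Invent. Math. 83 (1986).

\bibitem{K94} S. Kudla, \emph{Splitting metaplectic covers of dual reductive pairs}, Israel J. Math. 87 (1994).

\bibitem{KM} S. Kudla and J. Millson, \emph{The theta correspondence and harmonic forms, I}, Math. Ann. 274 (1986).

\bibitem{Lan} K.-W. Lan, \emph{Higher Koecher's principle}, Math. Res. Lett. 23 (2016).

\bibitem{Li90} J.-S. Li, \emph{Theta lifting for unitary representations with non-zero cohomology}, Duke Math. J. 61 (1990).

\bibitem{Li92} J.-S. Li, \emph{Non-vanishing theorems for the cohomology of certain arithmetic quotients}, J. Reine Angew. Math. 428 (1992).

\bibitem{Li97} J.-S. Li, \emph{Automorphic forms with degenerate Fourier coefficients}, Amer. J. Math. 119 (1997).

\bibitem{Mi} J. S. Milne, \emph{Canonical models of (mixed) Shimura varieties and automorphic vector bundles}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

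\bibitem{Mok} C. P. Mok, \emph{Endoscopic classification of representations of quasi-split unitary groups}, Mem. Amer. Math. Soc. 235 (2015).

\bibitem{Sh} G. Shimura, \emph{The special values of the zeta functions associated with cusp forms}, Comm. Pure Appl. Math. 29 (1976).

\bibitem{Su} J. Su, \emph{Coherent cohomology of Shimura varieties and automorphic forms}, arXiv:1810.12056.

\bibitem{Sun07} B. Sun, \emph{Matrix coefficients of cohomologically induced representations}, Compos. Math. 143 (2007).

\bibitem{Sun09} B. Sun, \emph{Positivity of matrix coefficients of representations with real infinitesimal characters}, Israel J. Math. 170 (2009).

\bibitem{SZ} B. Sun and C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).

\bibitem{Ya} S. Yamana, \emph{$L$-functions and theta correspondences}, Invent. Math. 196 (2014).

\end{thebibliography}

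\end{document}
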